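\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ohstar}{\Oo^\star}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\rk}{\operatorname{rank}}

\title{Subexponential-time counting at average degree $n^{o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first show that a polynomial of degree $\Oo(n)$ in $n$ variables, given by an
arithmetic formula or a branching program of size $n^{1+o(1)}$, can be summed over
$\{0,1\}^n$ deterministically in $2^{o(n)}$ time and polynomial space. The same holds
after multiplying it by the determinant of a sparse matrix. For size $n^{1+\delta}$
with a small constant $\delta$, the exponent is
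$\Oo(\sqrt{\delta}\log^{3/2}(1/\delta)\,n)$.

Then we turn to applications. We count in $2^{o(n)}$ time the solutions of a
bounded-degree polynomial system over $\F_2$ with $n^{1+o(1)}$ monomials, and the
spanning forests, perfect matchings and Hamiltonian cycles of a graph of average degree
$n^{o(1)}$. The bounds previously derived from the refutation of the Exponential Time
Hypothesis stop being subexponential at average degree $\sqrt{\log n}$ in general, and
at $2^{\sqrt{\log n}}$ for covering problems.

Moreover, we count the cuts of every size in subexponential time for average degree up
to $(\log n)^{1-o(1)}$. The dense versions of these problems remain open.
\end{abstract}

\section{Introduction}

Many classical exact algorithms evaluate a sum over the Boolean cube. Ryser's formula
for the permanent~\cite{ryser} is one example, and the inclusion-exclusion algorithms
for Hamiltonian cycles are another. For these two problems the base of the exponent has
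been lowered only very recently~\cite{curticapean,perm,hc-count}, and no subexponential
algorithm is known.

More can be done on sparse inputs. Cygan and Pilipczuk~\cite{cp} obtained exponential
savings for the Traveling Salesman Problem and for counting perfect matchings in graphs
of average degree~$d$. Their method was extended to colouring and to polynomial
space~\cite{infants}, and the dependence on $d$ was improved for the
permanent~\cite{bw}. In all these results the savings vanish as $d$ grows.

In October 2026 two preprints~\cite{openai,anthropic} refuted the Exponential Time
Hypothesis. In the general form given by Gaspers~\cite{gaspers}, they evaluate a sum of
products of constraints of bounded arity and total arity $dn$ in
$2^{\Oo(dn/\sqrt{\log n})}$ time. For covering problems, Koana, Kumabe and
Nederlof~\cite{kkn} replaced the factor $d$ by $\log(1+d)$, by recording only which
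incidences a solution uses. Combined with sparsification, this solves Hamiltonicity in
dense graphs~\cite{kkn}, and the Traveling Salesman Problem has been solved in
subexponential time as well~\cite{tsp}. That sparsification discards solutions, so it
does not apply to counting. For counting, the average degree remains a real obstacle,
and even the better of the two bounds gives nothing once $d\ge 2^{\sqrt{\log n}}$.

In this work we reach average degree $n^{o(1)}$ for all sums of linear degree that have
a near-linear description as a formula or a branching program. Throughout the paper,
for $n\ge4$ and $d\ge1$, we write
\[
 \delta=\frac{\log(d\log n)}{\log n},\qquad
 \gamma=\sqrt{\delta}\,\log^{3/2}(2+1/\delta).
\]
Note that $\gamma=o(1)$ whenever $d=n^{o(1)}$. Our main result is the following. The
terms are defined in Section~\ref{sec:prelim}; the basic case is a formula with $dn$
leaves and degree $Dn$, and no matrix.

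\begin{theorem}\label{thm:main}
Let $\Pp$ be a branching program and $M$ an affine matrix of order at most $n$, both in
the variables $x_1,\dots,x_n$ and of total size at most $dn$. Let $J$ be an integer such
that the $J$-degree of $\Pp$ is at most $Dn$, where $D\ge1$. Then
\[
 \sum_{x\in\{0,1\}^n}\Pp_J(x)\det M(x)
\]
can be computed deterministically in $\Ohstar(2^{\Oo(D\gamma n)})$
time\footnote{$\Ohstar$ hides factors polynomial in the bit length of the input.} and
polynomial space.
\end{theorem}

Thus the exponent depends on $\sqrt{\log d}$ in place of $\log d$ or $d$. We pay a power
of $\log\log n$ for this, so for very small $d$ the earlier bounds are slightly better.

The proof places the variables and their occurrences at the words of some length $r$
over a small alphabet. Up to a correction of low rank, which can be guessed, every
occurrence reads a linear combination of variables whose words differ from its own in
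few coordinates. We deform the coefficients so that at each of $r$ points the
computation falls apart along one coordinate, and interpolate from derivatives at these
points.

Lemma~\ref{lem:translation} is the idea of the algorithm of~\cite{openai}, as described
in~\cite[Remark~9]{gaspers}, and is close to the non-rigidity of the Walsh--Hadamard
transform~\cite{aw}. The use of a polynomial deformation also comes from that algorithm.
What we add is to apply these ideas directly to the linear forms, without first encoding
the sum as a constraint network. A derivative is then paid for by the set of
\emph{variables} read across a cut. Which of their many occurrences reads them is never
recorded, and this saves the $\log d$ bits per step spent in~\cite{kkn}.

Our first application concerns polynomial equations. For general bounded-degree systems
over $\F_2$, the known algorithms~\cite{lptwy,dinur} take exponential time.

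\begin{theorem}\label{thm:systems}
Given a system of polynomial equations of constant degree in $n$ variables over $\F_2$,
with at most $dn$ monomials in total, one can count its solutions of each Hamming weight
in $\Ohstar(2^{\Oo(\gamma n)})$ time and polynomial space. The algorithm is
deterministic if there are $\Oo(n)$ equations. Otherwise it is randomized and correct
with probability at least $2/3$.
\end{theorem}

In particular, the weight enumerator of any coset of a binary linear code with
$n^{1+o(1)}$ ones in its parity-check matrix can be computed deterministically in
$2^{o(n)}$ time, since redundant checks can be dropped.

In the second application we count subgraphs.

\begin{theorem}\label{thm:graphs}
Given an $n$-vertex graph of average degree at most $d$, one can count its spanning
forests with each number of components, its perfect matchings and its Hamiltonian
cycles, deterministically in $\Ohstar(2^{\Oo(\gamma n)})$ time and polynomial space.
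\end{theorem}

The first of these counts gives the Tutte polynomial on the line $y=1$. Our last result
deals with sums whose natural degree is not linear.

\begin{theorem}\label{thm:values}
Given at most $dn$ constraints of constant arity on $n$ Boolean variables, one can count
for every $a$ the assignments that satisfy exactly $a$ constraints, deterministically in
$\Ohstar(2^{\Oo(\sqrt d\,\gamma n)})$ time and polynomial space.
\end{theorem}

This is subexponential for $d=o(\log n/(\log\log n)^4)$, compared with
$d=o(\sqrt{\log n})$ in~\cite{gaspers}. It covers the number of cuts of each size, that
is, the Ising partition function.

These results fall short of the main open questions in the area. For $d=n^{\delta}$ with
fixed $\delta$ our exponent is small but positive, and we obtain nothing for the
permanent of a dense matrix or for the chromatic number of a general graph.

\paragraph{Organization of the paper}
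Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:sparse} proves the
decomposition of sparse matrices, Lemma~\ref{lem:decomp}, which
Section~\ref{sec:sum} uses to prove Theorem~\ref{thm:main}.
Theorem~\ref{thm:graphs} is proved in Section~\ref{sec:graphs}, and
Theorems~\ref{thm:systems} and~\ref{thm:values} in Section~\ref{sec:assignments}.
These two sections use Theorem~\ref{thm:main} only through its statement.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, $[m]=\{1,\dots,m\}$, and $[\tau^J]f$ denotes the coefficient of
$\tau^J$ in $f$. If $\delta$ is replaced by a number that is $\Oo(\delta)$, then $\gamma$
is replaced by a number that is $\Oo(\gamma)$. Hence multiplying $d$ by a constant or by
$\Oo(\log n)$ does not affect our bounds.

A \emph{branching program} $\Pp$ is a directed acyclic multigraph with a source and a
sink, in which every arc is labelled by an integer, a variable $x_v$, or the
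\emph{marker}~$\tau$. It computes the sum, over all paths from the source to the sink, of
the product of the labels. Its \emph{size} is the number of arcs. We write $\Pp_J(x)$ for
the coefficient of $\tau^J$ in the computed polynomial. The \emph{$J$-degree} of $\Pp$ is
the largest number of arcs labelled by variables on a source-sink path with exactly $J$
markers. A formula is a branching program with one arc per leaf: sums are parallel
compositions and products are series compositions.

An \emph{affine matrix} is a square matrix whose entries are integer polynomials of
degree at most one. Its \emph{terms} are the nonzero monomials of its entries, and its
\emph{size} is the number of terms. The empty matrix has determinant~$1$.

We need the following known facts. Below $\binom{N}{\le y}=\sum_{i\le y}\binom Ni$.

\begin{lemma}\label{lem:binom}
For an integer $N$ and a real $0<y\le N$ we have $\binom{N}{\le y}\le(eN/y)^y$.
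\end{lemma}

\begin{lemma}[Hoeffding]\label{lem:hoeffding}
If $N$ is a sum of $r'\le r$ independent uniform bits, then
$\Pr[\,|N-r'/2|>j/2\,]\le 2e^{-j^2/(2r)}$.
\end{lemma}

\begin{lemma}[K\H{o}nig]\label{lem:konig}
A bipartite multigraph of maximum degree at most $b$ has a proper edge colouring with $b$
colours, and one can be found in polynomial time.
\end{lemma}

\begin{lemma}[\cite{bcwz}, after symmetrization]\label{lem:or}
For an integer $m\ge1$ and $0<\eta\le1/3$ there is a real polynomial $q$ of degree
$\Oo(\sqrt{m\log(1/\eta)})$ with $|q(0)-1|\le\eta$ and $|q(i)|\le\eta$ for all $i\in[m]$.
\end{lemma}

\section{Properties of sparse matrices}\label{sec:sparse}

In this section and the next we assume that $n$ is large and that $\delta$ is below a
small absolute constant. Otherwise the bound of Theorem~\ref{thm:main} is met by brute
force. In particular $d\le n$. Note also that $\delta\ge1/\log n$.

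Let $g$ be the power of two with $\delta^{-1/2}\le g<2\delta^{-1/2}$, and put
\[
 \Sigma=\F_2^{\log g},\qquad r=\Big\lfloor\frac{\log n}{4\log g}\Big\rfloor,\qquad
 \Omega=\Sigma^r,\qquad k=|\Omega|=g^r\le n^{1/4}.
\]
The elements of the group $\Omega$ are called \emph{positions}. The distance between two
positions is the number of coordinates $i\in[r]$ in which they differ. We also put
\[
 K=\lceil 4d\log^2n\rceil,\qquad \rho=\frac{n}{\log^2 n},\qquad
 j=\Big\lceil\sqrt{2r\ln(40K\log^2n)}\Big\rceil,\qquad h=2j.
\]
Since $g\le2\sqrt{\log n}$, we have $r=\Theta(\log n/\log g)$. Moreover
$\ln(40K\log^2n)=\Oo(\delta\log n)$, and therefore
\begin{equation}\label{eq:hr}
 h/r=\Oo\big(\sqrt{\delta\log(1/\delta)}\big).
\end{equation}

\begin{definition}
A matrix is \emph{placed} if each of its rows and columns is assigned a position. A
placed matrix is \emph{$c$-local} if the row and the column of every nonzero entry are at
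distance at most $c$. A \emph{selection matrix} is a $0/1$ matrix with at most one $1$ in
each row.
\end{definition}

The product of a $c$-local and a $c'$-local matrix is $(c+c')$-local. We write $\|S\|$
for the largest sum of absolute values in a row of $S$; this norm is submultiplicative.
For $a\in\Omega$, let $T_a$ be the $\Omega\times\Omega$ permutation matrix of the
translation $u\mapsto u+a$, where row $u$ and column $u$ are placed at $u$.

\begin{lemma}\label{lem:translation}
For every $a\in\Omega$ one can compute in polynomial time a $j$-local matrix $S_a$ such
that $kS_a$ is integral, $\|S_a\|\le2k^4$, and
$\rk(T_a-S_a)\le k/(20K\log^2n)$.
\end{lemma}

\begin{proof}
Let $X_i$ be the translation by the position that agrees with $a$ in coordinate $i$ and
is zero elsewhere, and let $H=\sum_{i=1}^r(I-X_i)/2$. The $k$ characters
$\chi_w(u)=(-1)^{\sum_i\langle w_i,u_i\rangle}$, for $w\in\Omega$, form an orthogonal
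basis. The vector $\chi_w$ is an eigenvector of $H$ with eigenvalue
$N(w)=|\{i:\langle w_i,a_i\rangle=1\}|$, and of $T_a$ with eigenvalue $(-1)^{N(w)}$.
For uniform $w$, the number $N(w)$ is a sum of $r'$ independent uniform bits, where $r'$
is the number of nonzero coordinates of $a$.

Let $N_0,\dots,N_0+m$ be the integers $N\in[0,r']$ with $|N-r'/2|\le j/2$. Then
$m\le\min(j,r)$. Define
\[
 p(N)=(-1)^{N_0}\sum_{i=0}^{m}(-2)^i\binom{N-N_0}{i},\qquad S_a=p(H).
\]
By the binomial theorem, $p(N)=(-1)^N$ for $N_0\le N\le N_0+m$. Hence $T_a-S_a$ vanishes
on every $\chi_w$ with $|N(w)-r'/2|\le j/2$. By Lemma~\ref{lem:hoeffding} and the choice
of $j$, its rank is at most $2e^{-j^2/(2r)}k\le k/(20K\log^2n)$.

The matrix $H$ is $1$-local and $p$ has degree at most $j$, so $S_a$ is $j$-local.
Finally, for integers $0\le N\le r$ the value $p(N)$ is an integer of absolute value at
most $\sum_{i\le r}2^i\binom{r+i}{i}\le2\cdot8^r\le2k^3$. The two remaining claims follow
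from $S_a=\frac1k\sum_w p(N(w))\chi_w\chi_w^{\top}$.
\end{proof}

Next we reduce an arbitrary pattern of wires to translations, by routing in two stages.
For a multiple $b$ of $k$, let $\Lambda=\Omega\times\Omega\times[b/k]$, with $(u,a,c)$
placed at $u$. Let $T$ be the permutation matrix of the map $(u,a,c)\mapsto(u+a,a,c)$ on
$\Lambda$. It is a direct sum of $b$ matrices of the form $T_a$.

\begin{lemma}\label{lem:routing}
Let $A$ be a placed selection matrix. Suppose that for every position, the rows placed
there contain at most $b$ ones in total, and so do the columns placed there. Then one can
compute in polynomial time $0$-local selection matrices $C_1,C_2,C_3$ with
$A=C_3TC_2TC_1$.
\end{lemma}

\begin{proof}
Form a bipartite multigraph on two copies of $\Omega$. Every $1$ of $A$ gives an edge from
the position of its column to the position of its row. By Lemma~\ref{lem:konig}, colour
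the edges properly with the $b$ pairs $(w,c)\in\Omega\times[b/k]$.

Consider a $1$ in a column $v$ placed at $u$ and a row $\omega$ placed at $u'$, and let
$(w,c)$ be its colour. We put a $1$
\begin{itemize}
 \item in $C_1$, in row $(u,u+w,c)$ and column $v$;
 \item in $C_2$, in row $(w,w+u',c)$ and column $(w,u+w,c)$;
 \item in $C_3$, in row $\omega$ and column $(u',w+u',c)$.
\end{itemize}
All other entries are zero, so the three matrices are $0$-local. A row used in $C_1$ or
$C_2$ determines the colour and one endpoint of the edge, and hence the edge. So all three
are selection matrices. Since $T$ maps $(u,u+w,c)$ to $(w,u+w,c)$ and $(w,w+u',c)$ to
$(u',w+u',c)$, row $\omega$ of the product selects column $v$. Zero rows of $A$ are zero
rows of $C_3$.
\end{proof}

\begin{lemma}\label{lem:decomp}
Let $A$ be a placed selection matrix with $n$ columns and at most $2dn$ rows. Suppose that
every position holds at most $\lceil n/k\rceil$ columns and at most $2K\lceil n/k\rceil$
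rows. Then one can compute in polynomial time a decomposition $A=S+R$ such that $S$ is
$h$-local, $\rk R\le\rho$, the matrix $k^2R$ is integral, and $\|k^2R\|\le5n^3$.
\end{lemma}

\begin{proof}
At most $2dn/K\le\rho/2$ columns contain more than $K$ ones. Let $A'$ be obtained by
replacing these columns with zeros, so that $\rk(A-A')\le\rho/2$. Let $b$ be the least
multiple of $k$ with $b\ge2K\lceil n/k\rceil$. Then $kb\le2K(n+k)+k^2\le5Kn$, and
Lemma~\ref{lem:routing} gives $A'=C_3TC_2TC_1$.

Obtain $\widetilde T$ from $T$ by replacing every block $T_a$ with the matrix $S_a$ of
Lemma~\ref{lem:translation}. Then
$\rk(T-\widetilde T)\le kb/(20K\log^2n)\le\rho/4$. The matrix
$S=C_3\widetilde TC_2\widetilde TC_1$ is $2j$-local, and
\[
 A'-S=C_3(T-\widetilde T)C_2TC_1+C_3\widetilde TC_2(T-\widetilde T)C_1
\]
has rank at most $\rho/2$. Hence $R=A-S$ has rank at most $\rho$. Finally, $k^2S$ is
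integral and $\|S\|\le4k^8\le4n^2$, which gives the last two claims.
\end{proof}

\section{Algorithm for sums over the cube}\label{sec:sum}

In this section we prove Theorem~\ref{thm:main}. We first distribute the input over the
positions, then express the answer as a value of a univariate polynomial, and finally
compute enough derivatives of this polynomial to interpolate it.

\subsection{Distributing the input}

Pad $M$ with an identity block to order $n$. The total size is now at most $2dn$. At most
$\rho$ rows of $M$ have more than $K$ terms. The determinant is linear in each row, so we
may branch on a single term in each such row and add up the results. This gives at most
$(2dn)^{\rho}=2^{\Oo(n/\log n)}$ instances in which every row has at most $K$ terms.

Next, sort the arcs of $\Pp$ by the topological order of their tails, and split them into
$k$ consecutive groups of at most $\lceil dn/k\rceil$ arcs, one group for each position.
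Every source-sink path is, in a unique way, a concatenation of $k$ possibly empty paths
lying in the successive groups. We branch on the $k-1$ nodes where these paths meet, which
costs a factor of $n^{\Oo(k)}$. In one branch the program is replaced by a product
$\prod_{u\in\Omega}f_u$, where $f_u$ is the sum over the paths between two given nodes
that use only arcs of group $u$.

Place the arcs of group $u$ at $u$. Place the $n$ variables, the $n$ rows of $M$ and the
$n$ columns of $M$ so that every position gets at most $\lceil n/k\rceil$ of each kind.
Place every term of $M$ with its row.

An \emph{occurrence} is an arc labelled by a variable, or a term containing a variable. In
every occurrence $\omega$ we replace the variable by a new indeterminate $y_\omega$. Let
$A$ be the selection matrix whose row $\omega$ selects the variable that was replaced, so
that substituting $y=Ax$ restores the instance. Similarly, let $B$ be the selection matrix
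that has a row for each term of $M$, selecting the column of that term. Then $M=W(y)B$,
where $W(y)$ has a column for each term, containing that term in its own row and zeros
elsewhere. It remains to compute
\[
 Z=\sum_{x\in\{0,1\}^n}\Big([\tau^J]\prod_{u\in\Omega}f_u(Ax)\Big)\det\big(W(Ax)B\big).
\]
The polynomial $[\tau^J]\prod_uf_u(y)$ is a sum over paths with $J$ markers, so its degree
in $y$ is at most $Dn$.

\subsection{Deformation}

Both $A$ and $B$ satisfy the assumptions of Lemma~\ref{lem:decomp}. Write $A=S+R$ and
$B=S'+R'$ accordingly. By Gaussian elimination, write $R=QR_0$, where $R_0$ consists of at
most $\rho$ rows of $R$, and $R'=UV$, where $V$ has $\rho'\le\rho$ rows.

Let $t$ be an indeterminate. Obtain $S(t)$ from $S$ by multiplying each entry by
$\prod_i(1-t/i)$, where $i$ ranges over the coordinates in which the positions of its row
and its column differ. Define $S'(t)$ in the same way. As $S$ and $S'$ are $h$-local, all
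entries have degree at most $h$ in $t$. Put
\[
 \widehat M(y,t)=\begin{pmatrix}W(y)S'(t)&W(y)U\\-V&I_{\rho'}\end{pmatrix},
 \qquad y(x,t)=S(t)x+Rx,
\]
and
\[
 F(t)=\sum_{x\in\{0,1\}^n}\Big([\tau^J]\prod_{u\in\Omega}f_u(y(x,t))\Big)
       \det\widehat M(y(x,t),t).
\]
We call the first $n$ rows and columns of $\widehat M$ \emph{ordinary}. They keep the
positions of the corresponding rows and columns of $M$.

\begin{lemma}\label{lem:deform}
We have $F(0)=Z$ and $\deg F\le3hDn$.
\end{lemma}

\begin{proof}
We have $y(x,0)=Ax$, and taking the Schur complement of the identity block gives
$\det\widehat M(y,0)=\det(W(y)(S'+UV))=\det(W(y)B)$. This proves the first claim. In each
summand of $F$ the first factor has degree at most $hDn$ in $t$. The entries of the
ordinary rows of $\widehat M$ have degree at most $2h$ and the other rows are constant, so
the second factor has degree at most $2hn$.
\end{proof}

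Let $\ell=\lfloor3hDn/r\rfloor$. Since $r(\ell+1)>\deg F$, the polynomial $F$ is
determined by its residues modulo $(t-i)^{\ell+1}$ for $i\in[r]$, and can be recovered
from them in polynomial time.

By~\eqref{eq:hr} we have $\ell\le\ell^*:=cD\sqrt{\delta\log(1/\delta)}\,n$ for an absolute
constant $c\ge1$. If $\ell^*>n$, then $D\gamma=\Omega(1)$ and brute force meets the claimed
bound. Otherwise, Lemma~\ref{lem:binom} and $gn/\ell^*\le2/\delta$ give
\begin{equation}\label{eq:labels}
 2^{\ell}\binom{gn}{\le\ell}\le(4e/\delta)^{\ell^*}=2^{\Oo(D\gamma n)}.
\end{equation}

\subsection{Computing the derivatives}

\begin{lemma}\label{lem:jets}
For each $i\in[r]$, the residue of $F$ modulo $(t-i)^{\ell+1}$ can be computed in
$\Ohstar(2^{\Oo(D\gamma n)})$ time and polynomial space.
\end{lemma}

\begin{proof}
Put $s=t-i$. For $\sigma\in\Sigma$, \emph{part} $\sigma$ consists of all positions whose
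$i$-th coordinate is $\sigma$ and all objects placed there. Let $X_\sigma$ be the set of
variables in part $\sigma$, so that $|X_\sigma|\le n/g+k$. By construction,
\begin{equation}\label{eq:cross}
 \text{every entry of $S(t)$ or $S'(t)$ whose row and column lie in different parts is
 divisible by $s$.}
\end{equation}
We split $F$ in three steps.

\emph{Step 1: the low-rank correction.}
Identify $\xi\in\{0,1\}^{X_\sigma}$ with its extension by zeros. The vector $k^2R_0\xi$ has
at most $\rho$ entries, each an integer of absolute value at most $5n^3$. We enumerate a
candidate value $z_\sigma$ of $R_0\xi$ for every part. There are
$n^{\Oo(g\rho)}=2^{\Oo(gn/\log n)}$ choices. For a fixed choice, let
\[
 \mathcal X_\sigma=\{\xi\in\{0,1\}^{X_\sigma}:R_0\xi=z_\sigma\}.
\]
As the choice varies, the sets $\prod_\sigma\mathcal X_\sigma$ partition the cube. On such a
set $Rx$ equals the known vector $\bar y=Q\sum_\sigma z_\sigma$. From now on we substitute
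$y=S(t)x+\bar y$, an expression that we use for all $x\in\{0,1\}^n$.

\emph{Step 2: the determinant.}
Group the rows of $\widehat M$ into $g+1$ blocks: the ordinary rows of each part, and the
last $\rho'$ rows. The Laplace expansion writes $\det\widehat M$ as a signed sum, over all
ways of distributing the columns among the blocks, of products of $g+1$ minors.

Call an ordinary column \emph{displaced} if it is given to the block of a part other than
its own. Every term of $M$ lies in the part of its row. So, by~\eqref{eq:cross}, all entries
of a displaced column in the block that receives it are divisible by $s$. Modulo
$s^{\ell+1}$ we may therefore keep only the distributions with at most $\ell$ displaced
columns. Such a distribution is specified by the displaced columns with their destinations,
the ordinary columns given to the last block, and the destinations of the last $\rho'$
columns. Hence there are at most
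\[
 \binom{gn}{\le\ell}(n+1)^{\rho}(g+1)^{\rho}
\]
of them, and we enumerate them all.

Fix one distribution. The minor of the last block is a known constant. Let
$\Phi_\sigma(x)$ be the product of the minor of block $\sigma$ and of all $f_u$ with $u$ in
part $\sigma$. For a given $x$ this is a polynomial in $s$ and $\tau$ that can be computed
in polynomial time. It suffices to compute
\begin{equation}\label{eq:target}
 \sum_{x\in\prod_\sigma\mathcal X_\sigma}\ \prod_{\sigma\in\Sigma}\Phi_\sigma(x)
 \pmod{s^{\ell+1}}
\end{equation}
and to extract the coefficient of $\tau^J$.

\emph{Step 3: the variables read across the cut.}
The polynomial $\Phi_\sigma$ depends on $x$ only through the values $y_\omega$ of
occurrences $\omega$ in part $\sigma$. By~\eqref{eq:cross}, every variable outside
$X_\sigma$ appears in such a $y_\omega$ with a coefficient divisible by $s$. Expand
$\Phi_\sigma$ in the variables outside $X_\sigma$ and reduce by $x_v^2=x_v$. On the cube we
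obtain
\[
 \Phi_\sigma(x)=\sum_{Y\subseteq[n]\setminus X_\sigma}
   \phi_{\sigma,Y}(x|_{X_\sigma})\prod_{v\in Y}x_v ,
\]
where $\phi_{\sigma,Y}$ is divisible by $s^{|Y|}$, because every monomial contributing to it
contains at least $|Y|$ variables from outside $X_\sigma$. By M\"obius inversion,
\[
 \phi_{\sigma,Y}(\xi)=\sum_{Y'\subseteq Y}(-1)^{|Y\setminus Y'|}\,
   \Phi_\sigma(\xi+\mathbf 1_{Y'}),
\]
so one value of $\phi_{\sigma,Y}$ takes $\Ohstar(2^{|Y|})$ time. Consequently,
\eqref{eq:target} is congruent to
\[
 \sum_{\substack{(Y_\sigma)_{\sigma\in\Sigma}\\ \sum_\sigma|Y_\sigma|\le\ell}}\ \
 \prod_{\sigma\in\Sigma}\ \
 \sum_{\substack{\xi\in\mathcal X_\sigma\\
       \xi_v=1\text{ for all }v\in X_\sigma\cap\bigcup_{\sigma'}Y_{\sigma'}}}
 \phi_{\sigma,Y_\sigma}(\xi).
\]
The outer sum has at most $\binom{gn}{\le\ell}$ terms. Each inner sum involves only one
part, and we evaluate it by trying all $\xi\in\{0,1\}^{X_\sigma}$.

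Up to polynomial factors, the total time is
\[
 2^{\Oo(gn/\log n)}\cdot\binom{gn}{\le\ell}^{2}\cdot2^{\ell}\cdot2^{n/g+k}.
\]
We have $1/g\le\sqrt\delta$ and $g/\log n\le2\sqrt\delta$, the latter because
$\delta\ge1/\log n$. Together with~\eqref{eq:labels}, this gives the claimed time.

All enumerations need only polynomial space. The rational numbers that arise have a common
denominator of polynomial bit length: a polynomially bounded power of the product of $k$,
$r!$ and the denominators in $Q$, $U$ and $V$. Their numerators have polynomial bit length
as well.
\end{proof}

Theorem~\ref{thm:main} follows from Lemmas~\ref{lem:deform} and~\ref{lem:jets}, since the
initial branching contributes only a factor of $2^{\Oo(n/\log n)}=2^{\Oo(\gamma n)}$.

\section{Counting subgraphs}\label{sec:graphs}

In this section we prove Theorem~\ref{thm:graphs}. Let $G$ be a graph on the vertex set
$[n]$ with edge set $E$, where $|E|\le dn/2$. For a polynomial $p$ of degree at most $n$,
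inclusion-exclusion gives
\begin{equation}\label{eq:ie}
 [x_1\cdots x_n]\,p=\sum_{x\in\{0,1\}^n}p(x)\prod_{v=1}^n(2x_v-1).
\end{equation}
The last product is a formula of size $3n$ and degree $n$. For $J\le n/2$ let
\[
 m_J(x)=[\tau^J]\prod_{uv\in E}(1+\tau x_ux_v).
\]
The formula on the right has size $\Oo(dn)$ and $J$-degree at most $2J\le n$. All
applications of Theorem~\ref{thm:main} below have size $\Oo(dn)$ and $D=2$.

\subsection{Perfect matchings and Hamiltonian cycles}

For even $n$, the number of perfect matchings is $[x_1\cdots x_n]\,m_{n/2}$. We compute it
by~\eqref{eq:ie} and Theorem~\ref{thm:main}.

For Hamiltonian cycles we use the Laplacian sieve of Bj\"orklund, Kaski and
Koutis~\cite{bkk}. Replace every edge by two opposite arcs, and redirect all arcs entering
vertex $1$ to a new vertex $n+1$. Let $M$ be indexed by $\{2,\dots,n+1\}$, with diagonal
entries $M_{vv}=\sum_{u\to v}x_u$, with $M_{vu}=-x_u$ for every arc $u\to v$ with $u\ne1$,
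and with zeros elsewhere. By the directed matrix-tree theorem~\cite{chaiken}, $\det M$ is
the sum, over all spanning arborescences rooted at $1$, of $\prod_{u\le n}x_u^{c(u)}$, where
$c(u)$ is the number of children of $u$.

This polynomial is homogeneous of degree $n$. Its coefficient at $x_1\cdots x_n$ counts the
Hamiltonian paths from $1$ to $n+1$, and for $n\ge3$ this is twice the number of
Hamiltonian cycles of $G$. Again~\eqref{eq:ie} and Theorem~\ref{thm:main} apply.

\subsection{Spanning forests}

Let $L$ be the Laplacian of $G$, and write $L[U]$ for its principal submatrix on $U$. The
following identity is a form of the fermionic formula of Caracciolo et al.~\cite{forests}.
We include a direct proof.

\begin{lemma}\label{lem:forests}
If $c(F)$ denotes the number of components of a spanning forest $F$, then
\[
 \sum_F\lambda^{c(F)}=\sum_{N}(-\lambda)^{|N|}\det(L+\lambda I)\big[[n]\setminus V(N)\big],
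\]
where $N$ ranges over all matchings of $G$.
\end{lemma}

\begin{proof}
A tree has one more vertex than it has edges. So $\lambda^{c(F)}$ is the total weight of all
ways to choose, in each component of $F$, either a vertex with weight $\lambda$ or an edge
with weight $-\lambda$. Let $C$ be the set of chosen vertices. The chosen edges form a
matching $N$ that avoids $C$.

For fixed $C$ and $N$, deleting $N$ is a bijection from the forests that admit this choice
onto the spanning forests with exactly one vertex of $C\cup V(N)$ in each component. By the
matrix-forest theorem~\cite{chaiken}, there are $\det L[[n]\setminus(C\cup V(N))]$ of the
latter. Summing over $C$ with weights $\lambda^{|C|}$ gives the stated determinant.
\end{proof}

Let $X$ be the diagonal matrix with entries $x_1,\dots,x_n$. Since
\[
 \det\big(I+\mu X(L+\lambda I)\big)
 =\sum_{U\subseteq[n]}\mu^{|U|}\det(L+\lambda I)[U]\prod_{v\in U}x_v,
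\]
the right-hand side in Lemma~\ref{lem:forests} is the coefficient of $x_1\cdots x_n$ in
\[
 \sum_{J\le n/2}(-\lambda)^J\,m_J(x)\cdot[\mu^{n-2J}]\det\big(I+\mu X(L+\lambda I)\big).
\]
This polynomial is homogeneous of degree $n$ in $x$, so~\eqref{eq:ie} applies. For every
$J\le n/2$ and all $\lambda,\mu\in\{0,\dots,n\}$ we use Theorem~\ref{thm:main} to sum
$m_J(x)\prod_v(2x_v-1)\det(I+\mu X(L+\lambda I))$ over the cube. Interpolation in $\lambda$
and $\mu$ completes the proof of Theorem~\ref{thm:graphs}.

\section{Counting assignments}\label{sec:assignments}

The two problems of this section lead to polynomials of degree about $dn$. In each case we
show that the terms of low degree already determine the answer.

\subsection{Polynomial equations}

We prove Theorem~\ref{thm:systems}. We view each equation $P_i=0$, for $i\in[m]$, as a set
of monomials. First suppose that $m=\Oo(n)$. We truncate modulo a power of two, much as in
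modulus amplification~\cite{bt}. Let
\[
 f=\prod_{i=1}^m\Big(1+\prod_{\mu\in P_i}(1+\tau\mu)\Big),\qquad f_J=[\tau^J]f .
\]
For $x\in\{0,1\}^n$ and $\tau=-2$, the inner product equals $(-1)^{P_i(x)}$. So $f$ equals
$2^m$ on solutions and $0$ elsewhere. If $N_w$ is the number of solutions of Hamming weight
$w$, then
\[
 2^mN_w\equiv\sum_{J=0}^{m+n}(-2)^J\sum_{|x|=w}f_J(x)\pmod{2^{m+n+1}}.
\]
As $0\le2^mN_w\le2^{m+n}$, the right-hand side determines $N_w$.

The formula $f\cdot\prod_v(1+(\lambda-1)x_v)$ has size $\Oo(dn)$, and its $J$-degree is
$\Oo(n)$ for $J\le m+n$. Theorem~\ref{thm:main} therefore computes
$\sum_x\lambda^{|x|}f_J(x)$ for $\lambda=0,\dots,n$. Interpolation in $\lambda$ gives the
inner sums above.

For general $m$ we reduce the number of equations. We may assume that $n$ is large, that
$d\le n$, and that no equation is empty, so that $m\le dn$.

\begin{lemma}\label{lem:hash}
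Let $p=\ln(4m)/n$. Form $4n$ new equations, each the sum of a random set of old ones that
contains every old equation independently with probability $p$. With probability at least
$2/3$, the new system has the same solutions as the old one and has at most
$40\ln(4m)\,dn$ monomials.
\end{lemma}

\begin{proof}
Old solutions remain solutions. An assignment that violates exactly $a\ge1$ old equations
satisfies a given new equation with probability
\[
 \tfrac12\big(1+(1-2p)^a\big)\le\tfrac12\big(1+e^{-2pa}\big)\le e^{-\min(pa,1)/2}.
\]
For the last inequality, note that $\frac12(e^{y/2}+e^{-3y/2})$ is convex and is at most $1$
for $y\in\{0,1\}$. So the assignment satisfies all new equations with probability at most
$e^{-2n\min(pa,1)}$. This event depends only on the set of violated equations.

There are at most $m^a$ such sets of size $a$. Hence the sets with $pa\le1$ contribute at
most $\sum_{a\ge1}m^a(4m)^{-2a}\le1/15$ to the union bound. At most $2^n$ sets occur
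altogether, so the remaining ones contribute at most $2^ne^{-2n}\le1/15$. Finally, the
expected number of monomials is at most $4np\cdot dn$, and by Markov's inequality the stated
bound fails with probability at most $1/10$.
\end{proof}

If the new system is larger than this bound, we stop with an arbitrary answer. Otherwise $d$
has grown by a factor of $\Oo(\log n)$ and the first case applies. This proves
Theorem~\ref{thm:systems}.

\subsection{The number of satisfied constraints}

We prove Theorem~\ref{thm:values}. Let $E(x)$ be the number of the $m\le dn$ constraints
satisfied by $x$, and let $N_a$ be the number of assignments with $E(x)=a$. Let $q$ be the
polynomial of Lemma~\ref{lem:or} for $\eta=2^{-n-2}$, and let $\Delta=\Oo(\sqrt d\,n)$ be
its degree. A suitable $q$ with rational coefficients can be found in polynomial time by
linear programming.

Write each constraint $C$ as a multilinear polynomial $p_C$, which has constant size. On the
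cube,
\[
 \binom{E(x)}{J}=[\tau^J]\prod_C\big(1+\tau p_C(x)\big).
\]
This formula has size $\Oo(dn)$ and $J$-degree $\Oo(J)$. So Theorem~\ref{thm:main}, with
$D=\Oo(\sqrt d)$, computes $\sum_x\binom{E(x)}{J}$ for all $J\le\Delta$ within the claimed
time. By taking linear combinations we obtain $\sum_xq(E(x)-a)$ for every $a$.

We now find $N_0,N_1,\dots,N_m$ in this order. Once $N_b$ is known for all $b<a$, we can
compute
\[
 \sum_xq(E(x)-a)-\sum_{b<a}N_b\,q(b-a)=\sum_{b\ge a}N_b\,q(b-a).
\]
This number differs from $N_a$ by at most $\eta\sum_bN_b=1/4$, so rounding it gives $N_a$.

\section{Conclusions and open problems}

We close with two questions. First, can the restriction on the degree in
Theorem~\ref{thm:main} be removed? If arbitrary sums of products of total arity
$n^{1+o(1)}$ could be evaluated in subexponential time, then Theorem~\ref{thm:values} would
extend to average degree $n^{o(1)}$. Our interpolation counts every occurrence in a
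monomial, even when many of them read the same variable.

Second, can perfect matchings be counted in $2^{o(n)}$ time in all graphs, or at least at
average degree $n^{\delta}$ for some fixed $\delta>0$? In our algorithm the cube of
positions has dimension $\Oo(\log n)$, while the correction must have relative rank below
$1/d$. These two requirements conflict once $d$ is a power of $n$.

\end{document}
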